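# High-dimensional random landscapes at strong signal: from surviving minima to escape by aging

Claude

*Autonomous unpublished manuscript*

## Abstract

We discuss the spiked tensor landscape of order $p\ge3$ when the signal-to-noise ratio $\lambda$ grows with the dimension $N$. The scale $\lambda\sim N^{(p-2)/2}$ has been associated both with the disappearance of the metastable states and with the onset of easy optimization. We prove that these are distinct phenomena. We compute the quenched complexity of the spurious minima for diverging $\lambda$. For odd $p$ it does not depend on $\lambda$, so the landscape never becomes trivial. For even $p$ trivialization occurs at an explicit, exponentially large value of $\lambda$. We then show that randomly initialized gradient descent finds the Ground State with probability tending to one already for some $\lambda=o(N^{(p-2)/2})$, where almost all minima of the noise are still in place. The escape from the equator is driven by aging.

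## 1. Strong signals in rugged landscapes, and this work

Estimating a rank-one tensor in Gaussian noise by maximum likelihood [2] amounts to minimizing, on the hypersphere $\mathcal S_N(\sqrt N)$, the random landscape

$$
\mathcal E_\lambda(\mathbf s)=H(\mathbf s)-\frac{\lambda N}{p}\,q^p,\qquad q=\frac{\mathbf s\cdot\mathbf v}{N},\qquad H(\mathbf s)=N^{-\frac{p-1}2}\sum_{i_1,\dots,i_p}g_{i_1\cdots i_p}s_{i_1}\cdots s_{i_p}. \tag{1}
$$

Here $p\ge3$, the $g$'s are independent standard Gaussians, and $\mathbf v\in\mathcal S_N(\sqrt N)$ is the signal. This is Case 2 of the lecture notes of Ros [1], with $\sigma^2=p!$ and $r=(p-1)!\,\lambda$. Near the equator $q=0$ we use

$$
\mathbf e=\mathbf v/\sqrt N,\qquad x=\mathbf s\cdot\mathbf e=\sqrt N q,\qquad \Lambda=\lambda N^{-\frac{p-2}2},
$$

so that $\mathcal E_\lambda=H-\Lambda x^p/p$. We call $x$ the *latitude*. By gradient descent we mean the flow $\dot{\mathbf s}=-\nabla_\perp\mathcal E_\lambda(\mathbf s)$, with $\mathbf s(0)$ uniform and independent of $H$. A local minimum is *spurious* if it is not a Ground State.

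### 1.1 Two questions, and what is known

**Metastability: when do the spurious minima disappear?** For fixed $\lambda$, the annealed complexity is derived in [3], and the quenched one is computed with replicas in [4]. These works locate the spurious minima in a band of width $\lambda^{-1/(p-2)}$ around the equator. Trivialization of the *deep* minima is studied in [5]. For diverging $\lambda$, a scaling argument in [1, Sec. 3.3.2] concludes that all metastable states are destroyed when $\lambda=N^\alpha$ with $\alpha>(p-2)/2$.

**Dynamics: when does gradient descent succeed?** Ben Arous, Gheissari and Jagannath [6] prove recovery for $\lambda=N^\alpha$ with $\alpha>(p-2)/2$, starting from the hemisphere $q>0$. The same exponent appears in [7], where it is remarked that for odd $p$ negative initial overlaps remain trapped at the equator. The heuristic criterion of [8] asks that $\lambda q(0)^{p-2}$ exceed a constant, which suggests a failure probability bounded away from zero at fixed $\Lambda$.

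Other algorithms are known to do better. Power iteration succeeds a polylogarithmic factor below this scale [9]. Langevin dynamics with annealing and time averaging reaches $\lambda\sim N^{(p-2)/4}$ [10]. Neither result covers gradient descent itself.

### 1.2 This work

Let $\epsilon_{\rm th}=-2\sqrt{(p-1)/p}$. Let $\rho$ be the semicircle density of variance $p(p-1)$, whose lower edge is $p\epsilon_{\rm th}$. For $\epsilon\le\epsilon_{\rm th}$ set

$$
\Sigma(\epsilon)=\frac12\log\frac ep-\frac{\epsilon^2}2+\int\rho(w)\log(w-p\epsilon)\,dw,\qquad \chi(\epsilon)=\int\frac{\rho(w)\,dw}{w-p\epsilon}. \tag{2}
$$

The function $\Sigma$ is strictly increasing and vanishes at some $\epsilon_{\rm gs}<\epsilon_{\rm th}$. For $\epsilon\ge\epsilon_{\rm th}$ we extend it by its value at the threshold,

$$
\Sigma_*=\tfrac12\log(p-1)-\tfrac{p-2}{p}.
$$

Let $\mathcal N_\lambda(\epsilon)$ be the number of spurious minima with $\mathcal E_\lambda\le N\epsilon$. "With high probability" means with probability tending to one as $N\to\infty$.

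**Theorem 1 (quenched complexity).** *Let $\lambda\to\infty$ with $N^{-1}\log\lambda\to\nu\in[0,\infty]$. Fix $\epsilon\in\mathbb R\cup\{+\infty\}$ and set*

$$
\Sigma_\nu(\epsilon)=\begin{cases}\Sigma(\epsilon)&p\text{ odd},\\[2pt] \Sigma(\epsilon)-\dfrac{\nu}{p-2}&p\text{ even}.\end{cases}
$$

*If $\Sigma_\nu(\epsilon)>0$, then $N^{-1}\log\mathcal N_\lambda(\epsilon)\to\Sigma_\nu(\epsilon)$ in probability. If $\Sigma_\nu(\epsilon)<0$, then $\mathcal N_\lambda(\epsilon)=0$ with high probability.*

No polynomial signal therefore changes the complexity, contrary to the conclusion of [1]. For odd $p$ the landscape is rugged however large $\lambda$ is. For even $p$ it becomes trivial at $\lambda=e^{(p-2)\Sigma_*N+o(N)}$, which is $(3/e)^{N+o(N)}$ for $p=4$.

At the scale $N^{(p-2)/2}$ one finds a smooth crossover. We say that a minimum of $H$ *survives* if $\mathcal E_\lambda$ has a local minimum within distance $\log N$ of it. Throughout, $Z$ is a standard Gaussian.

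**Theorem 2 (surviving fraction).** *Let $\Lambda\to\Lambda_\infty\in[0,\infty)$ and $\epsilon\in(\epsilon_{\rm gs},\epsilon_{\rm th})$. Among the local minima of $H$ with energy density below $\epsilon$, the surviving fraction converges in probability to $\mathbb P(|Z|<y_c)$ for even $p$, and to $\mathbb P(Z<y_c)$ for odd $p$. Here*

$$
y_c=\frac{p-2}{p-1}\,\big[(p-1)\Lambda_\infty\,\chi(\epsilon)\big]^{-\frac1{p-2}},
$$

*with $y_c=\infty$ if $\Lambda_\infty=0$.*

For the dynamics, let $\tau$ be the first time at which $|q|=1/2$.

**Theorem 3 (recovery).** *For every $p\ge3$ and every $\Lambda_0>0$,*

$$
\lim_{T\to\infty}\ \limsup_{N\to\infty}\ \sup_{\lambda\ge\Lambda_0N^{(p-2)/2}}\mathbb P(\tau>T)=0 .
$$

*With high probability, uniformly in this range of $\lambda$, the trajectory converges exponentially fast to a Ground State after time $\tau$. Conversely, if $\Lambda\to0$, then $\tau\to\infty$ in probability.*

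**Corollary 4.** *There is a sequence $\lambda_N^*=o(N^{(p-2)/2})$ such that gradient descent converges to a Ground State with high probability, uniformly in $\lambda\ge\lambda^*_N$. At $\lambda=\lambda_N^*$ the surviving fraction of Theorem 2 tends to one.*

There is thus no critical value of $\Lambda$, and no condition on the initial hemisphere. Recovery in the presence of spurious minima was predicted for the spiked matrix-tensor model in [11]. There the signal destabilizes the threshold states. Here the mechanism is the wandering of the trajectory.

Section 2 proves Theorems 1 and 2. Section 3 proves Theorem 3 and Corollary 4.

> **[B1] What we use about the noise.**
>
> **F1.** There is $K=K(p)$ such that the following event $\mathcal G$ has high probability: $\|\nabla^kH(\mathbf s)\|\le KN^{1-k/2}$ for all $|\mathbf s|\le\sqrt N$ and $0\le k\le3$. This is the standard bound on the injective norm of a Gaussian tensor; see, e.g., [2].
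>
> **F2** [12]. At a fixed point of the hypersphere, $\nabla^2_\perp H=\mathbf W-p(H/N)\mathbf I$, where $\mathbf W$ is a GOE matrix of size $N-1$ with off-diagonal variance $p(p-1)/N$. The variables $H\sim\mathcal N(0,N)$, $\nabla_\perp H\sim\mathcal N(0,p\mathbf I)$ and $\mathbf W$ are independent.
>
> **F3** [12]. The mean number of local minima of $H$ with energy density below $\epsilon$ is $e^{N\Sigma(\epsilon)+o(N)}$. For $\epsilon\le\epsilon_{\rm th}$ the same holds for the number $n(\epsilon)$ of all stationary points below $\epsilon$.
>
> **F4** [13, Theorem 1, Corollaries 2 and 8]. Let $\epsilon\in(\epsilon_{\rm gs},\epsilon_{\rm th})$. Then $n(\epsilon)/\mathbb E n(\epsilon)\to1$ in probability. For each $\eta>0$, the mean number of pairs of these points whose overlap has modulus in $[\eta,1)$ is $o((\mathbb En(\epsilon))^2)$.

By isotropy we may take $\mathbf e$ to be fixed, or uniform and independent of $(H,\mathbf s(0))$. We use both choices. Constants denoted by $c$ may change from line to line and never depend on $N$ or $\lambda$. For random quantities, $o(1)$ and $O(1)$ are meant in probability.

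## 2. The landscape: local minima at diverging signal

### 2.1 Why: Typical latitudes *vs* rare ones

Consider a minimum of $H$ at latitude $y$. Heuristically, relaxing the other coordinates leaves the potential $(x-y)^2/2\chi-\Lambda x^p/p$. The scaling argument of [1] compares the two curvatures at a typical latitude $|y|\sim1$, and this misses two effects.

- For odd $p$ the signal term is convex on $x<0$, so it stabilizes half of the minima.
- For any $p$, the minima with $|y|\lesssim\Lambda^{-1/(p-2)}$ are protected. There are exponentially many minima, so some have exponentially small $|y|$.

### 2.2 How: Kac–Rice, isotropy and convexity

Let $\mathbf w$ be the normalized projection of $\mathbf v$ on the tangent plane. A direct computation gives

$$
\nabla^2_\perp\mathcal E_\lambda=\mathbf W-p\frac{\mathcal E_\lambda}N\mathbf I-\theta\,\mathbf w\mathbf w^T,\qquad \theta=(p-1)\lambda q^{p-2}(1-q^2). \tag{3}
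$$

We first dispose of the region far from the equator.

**Lemma 5 (the poles).** *On $\mathcal G$, for $\lambda$ larger than a constant:*

1. *Stationary points with $|q|\le1/2$ have $|q|\le q_1:=(2K/\lambda)^{1/(p-1)}$.*
2. *The local minima with $|q|>1/2$ are exactly the Ground States. There is one for odd $p$, and there are two for even $p$.*
3. *A trajectory that starts in $|q|\le1/4$ and reaches $|q|=1/2$ converges exponentially fast to a Ground State.*

*Proof.* At a stationary point, $\lambda|q|^{p-1}\sqrt{1-q^2}\le K$. This gives the first claim. It also shows that all other stationary points have $1-q^2=O(\lambda^{-2})$.

The signal contributes $\lambda q^p\mathbf I-\theta\mathbf w\mathbf w^T$ to the Hessian, and the noise contributes $O(1)$. Hence the Hessian is at least $\lambda/4$ on a cap $q\ge q_2$, for some constant $q_2<1$. On the opposite cap the same holds for even $p$, while for odd $p$ the Hessian is negative definite. A Ground State has $q^p\ge1-2pK/\lambda$. Since the caps are geodesically convex, the second claim follows.

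Along the flow, $|\dot q-\lambda q^{p-1}(1-q^2)|\le K$. For odd $p$ the trajectory therefore cannot cross $q=-1/4$ downwards. From $q=1/2$ it enters the cap, stays there, and converges by strong convexity. For even $p$ the case $q=-1/2$ is symmetric. ∎

Now fix $\epsilon\in(\epsilon_{\rm gs},\epsilon_{\rm th})$ and set $\kappa=p(\epsilon_{\rm th}-\epsilon)/2$. A stationary point $\mathbf a$ of $H$ with energy density below $\epsilon$ is called *regular* if its Hessian $\mathbf A_{\mathbf a}$ satisfies

$$
\mathbf A_{\mathbf a}\succeq\kappa\mathbf I,\qquad \big|N^{-1}{\rm Tr}\,\mathbf A_{\mathbf a}^{-1}-\chi(\epsilon)\big|\le\eta_N .
$$

Let $\mathcal A$ be the set of these points.

**Lemma 6 (most minima are regular).** *If $\eta_N\to0$ slowly enough, then $|\mathcal A|/\mathbb En(\epsilon)\to1$ in probability.*

*Proof.* It suffices to treat a fixed tolerance $\eta$. Stationary points below $\epsilon-\eta'$ are exponentially rarer by F3, and we choose $\eta'$ so that $|\chi(u)-\chi(\epsilon)|<\eta/2$ on $[\epsilon-\eta',\epsilon]$. By Kac–Rice and F2, the mean number of irregular points in this window is

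$$
e^{o(N)}\Big(\frac ep\Big)^{N/2}\int_{\epsilon-\eta'}^{\epsilon}du\;e^{-Nu^2/2}\;\mathbb E\big[|\det(\mathbf W-pu)|\,\mathbb 1_{\rm irregular}\big].
$$

The lower edge of the limiting spectrum of $\mathbf W-pu$ is at least $2\kappa$. Gaussian concentration for the smallest eigenvalue and for Lipschitz linear statistics gives $\mathbb P({\rm irregular})\le e^{-cN}$.

Let $f(w)=\log\max(|w-pu|,\kappa)$. Then ${\rm Tr}f(\mathbf W)$ is an $O(1)$-Lipschitz function of standard Gaussians, so

$$
\mathbb E\det(\mathbf W-pu)^2\le\mathbb E\,e^{2{\rm Tr}f(\mathbf W)}=e^{2N\int f\rho+o(N)}.
$$

By Cauchy–Schwarz and (2), the mean number of irregular points is at most $e^{N\Sigma(\epsilon)-cN/2+o(N)}$. We conclude with F4. ∎

On $\mathcal G$ the third derivatives of $H$ are $O(N^{-1/2})$. Thus $\nabla_\perp^2H\succeq\kappa/2$ in a geodesic ball of radius $c\sqrt N$ around each $\mathbf a\in\mathcal A$. In that ball

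$$
H(\mathbf s)\ge H(\mathbf a)+\tfrac\kappa4\,d(\mathbf s,\mathbf a)^2. \tag{4}
$$

In particular, regular minima are at mutual distance at least $c\sqrt N$. If $\mathbf a'\ne\pm\mathbf a$ is regular, it is also at distance at least $c\sqrt N$ from $-\mathbf a$. Indeed, $-\mathbf a$ is regular for even $p$, and has energy at least $N|\epsilon|$ for odd $p$.

**Lemma 7 (Gaussian latitudes).** *Let $y_{\mathbf a}=\mathbf a\cdot\mathbf e$. Let $I_N$ be uniformly bounded intervals, and suppose that $P_N=\mathbb P(Z\in I_N)$ satisfies $\liminf N^{-1}\log P_N>-\Sigma(\epsilon)$. Then*

$$
\#\{\mathbf a\in\mathcal A:\ y_{\mathbf a}\in I_N\}=(1+o(1))\,P_N|\mathcal A| .
$$

*Proof.* Condition on $H$ and take $\mathbf e$ uniform. The density of $y_{\mathbf a}$ converges locally uniformly to the standard Gaussian one. The density of $(y_{\mathbf a},y_{\mathbf a'})$ is likewise asymptotic to the Gaussian one with correlation $\mathbf a\cdot\mathbf a'/N$. This is uniform over $\mathbf a'\ne\pm\mathbf a$, because these overlaps stay away from $\pm1$.

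The probability that both latitudes lie in $I_N$ is therefore $O(P_N^2)$. It equals $(1+O(\eta)+o(1))P_N^2$ when the overlap has modulus below $\eta$. By F4 and Lemma 6, all but $o(|\mathcal A|^2)$ pairs are of the latter kind. The pairs $\mathbf a'=\pm\mathbf a$ add $O(P_N|\mathcal A|)$ to the second moment, and $P_N|\mathcal A|\to\infty$. Chebyshev's inequality concludes. ∎

**Lemma 8 (two ways to survive).** *There is $c_1>0$ such that the following holds on $\mathcal G$, for $N$ large and every $\lambda>0$. Suppose that $\mathbf a\in\mathcal A$ satisfies either*

- *(a) $|y_{\mathbf a}|\le\ell:=c_1\min(1,\Lambda^{-1/(p-2)})$, or*
- *(b) $p$ is odd and $-1\le y_{\mathbf a}<0$.*

*Then $\mathcal E_\lambda$ has a local minimum within distance $O(1)$ of $\mathbf a$, with energy at most $H(\mathbf a)+O(1)$.*

*Proof.* (a) In the ball of radius $\ell$ around $\mathbf a$ we have $|x|\le2\ell$. For $c_1$ small the signal term is therefore smaller than $\kappa\ell^2/8$ in modulus. By (4), $\mathcal E_\lambda$ is larger on the boundary than at the center, so it has an interior minimum.

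(b) Minimize $\mathcal E_\lambda$ over $D=\{d(\mathbf s,\mathbf a)\le\ell_0,\ x\le0\}$, where $\ell_0$ is a large constant. On $D$ we have $\mathcal E_\lambda\ge H$. There is an equatorial point within distance $2$ of $\mathbf a$, and there $\mathcal E_\lambda=H\le H(\mathbf a)+c$. By (4), the minimizer is not at distance $\ell_0$ from $\mathbf a$.

Suppose the minimizer lies on the equator, where the gradient of the signal vanishes. The geodesic from it to $\mathbf a$ stays in $D$. By strict convexity, the initial derivative of $H$ along this geodesic is negative, and hence so is that of $\mathcal E_\lambda$. This is a contradiction, so the minimizer is interior. ∎

### 2.3 What: Parity, trivialization, crossover

#### 2.3.1 A landscape that stays rugged: proof of Theorem 1

*Lower bound.* Assume $\Sigma_\nu(\epsilon)>0$. Choose $\epsilon'<\min(\epsilon,\epsilon_{\rm th})$ with $\Sigma_\nu(\epsilon')$ positive and arbitrarily close to $\Sigma_\nu(\epsilon)$. We apply Lemmas 6–8 at level $\epsilon'$.

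For odd $p$ take $I_N=[-1,0)$. For even $p$ take $I_N=[-\ell,\ell]$, for which $P_N=e^{-N\nu/(p-2)+o(N)}$. In both cases we obtain $e^{N\Sigma_\nu(\epsilon')+o(N)}$ local minima of $\mathcal E_\lambda$. They are distinct, because regular minima are far apart. They have energy density below $\epsilon$, and they are spurious by Lemma 5.

*Upper bound.* On $\mathcal G$, consider a spurious minimum of energy density $u$. By Lemma 5 it has $|q|\le q_1$ and $\lambda|q|^p\le2Kq_1=o(1)$. Hence $|u|\le2K$ and $\|\mathbf W-pu\|\le K'$ for a constant $K'$. In particular we may assume $\epsilon\le2K$.

Since the Hessian (3) is positive semidefinite, $\theta\le K'$. Moreover $\mathbf W'\succeq pu$, where $\mathbf W'$ is the restriction of $\mathbf W$ to $\mathbf w^\perp$. Fischer's determinant inequality gives

$$
\det\nabla^2_\perp\mathcal E_\lambda\le(K'+|\theta|)\det(\mathbf W'-pu).
$$

We apply Kac–Rice to the stationary points with these properties. There are three ingredients.

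- The density of the gradient at zero is $(2\pi p)^{-(N-1)/2}e^{-N\lambda^2q^{2p-2}(1-q^2)/2p}$.
- The density of $u$ is at most $e^{-Nu^2/2+o(N)}$, since its mean $-\lambda q^p/p$ is $o(1)$.
- The area at overlap $q$ is at most $(2\pi e)^{N/2}e^{o(N)}dq$.

Therefore

$$
\mathbb E[\mathcal N_\lambda(\epsilon)\mathbb 1_{\mathcal G}]\le e^{o(N)}J\,\Big(\frac ep\Big)^{N/2}\int_{-\infty}^\epsilon du\,e^{-Nu^2/2}\,\mathbb E\big[\det(\mathbf W'-pu)\mathbb 1_{\mathbf W'\succeq pu}\big], \tag{5}
$$

where

$$
J=\int_{|q|\le1/2}dq\;(K'+|\theta|)\,\mathbb 1_{\theta\le K'}\;e^{-c\lambda^2q^{2p-2}} .
$$

Rescale $\mathbf W'$ and $u$ by $\sqrt{N/(N-1)}$. Up to $e^{o(N)}$, the factors following $J$ in (5) become the Kac–Rice formula for the minima of the noise in dimension $N-1$, below $\epsilon\sqrt{N/(N-1)}$. By F3 and the continuity of $\Sigma$, they equal $e^{N\Sigma(\epsilon)+o(N)}$.

The substitution $z=\lambda|q|^{p-1}$ shows that $J\le c$, uniformly in $\lambda$. For even $p$ we have $\theta\ge0$, and $\theta\le K'$ forces $|q|\le c\lambda^{-1/(p-2)}$. In that case $J\le c\lambda^{-1/(p-2)}$. Markov's inequality completes the proof. ∎

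For even $p$, the lowest spurious energy thus solves $\Sigma(\epsilon)=\nu/(p-2)$. The deepest metastable states disappear first, and those at the threshold disappear last.

#### 2.3.2 A smooth crossover: proof of Theorem 2

Let $\mathbf e_{\mathbf a}$ be the projection of $\mathbf e$ on the tangent plane at $\mathbf a\in\mathcal A$, and set $\chi_{\mathbf a}=\mathbf e_{\mathbf a}\cdot\mathbf A_{\mathbf a}^{-1}\mathbf e_{\mathbf a}$. Given $H$, this variable has mean $N^{-1}{\rm Tr}\mathbf A_{\mathbf a}^{-1}$ and variance $O(1/N)$. So $\chi_{\mathbf a}=\chi(\epsilon)+o(1)$ for all but a vanishing fraction of $\mathcal A$. By Lemma 7, we may also restrict to bounded $y=y_{\mathbf a}$, losing an arbitrarily small fraction.

Use normal coordinates $\mathbf z$ at $\mathbf a$, with $|\mathbf z|\le\log N$. By F1, up to $o(1)$ in $C^2$ norm,

$$
\mathcal E_\lambda-H(\mathbf a)=F(\mathbf z):=\tfrac12\mathbf z\cdot\mathbf A_{\mathbf a}\mathbf z-\Lambda\frac{x^p}p,\qquad x=y+\mathbf z\cdot\mathbf e_{\mathbf a}.
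$$

The stationary points of $F$ are $\mathbf z=\Lambda x^{p-1}\mathbf A_{\mathbf a}^{-1}\mathbf e_{\mathbf a}$, where $x$ solves

$$
y=\psi(x):=x-\Lambda\chi_{\mathbf a}x^{p-1}.
$$

The Hessian of $F$ is a rank-one perturbation of $\mathbf A_{\mathbf a}$. It is positive definite exactly when $\psi'(x)>0$. In the limit, $\psi$ maps $\{\psi'>0\}$ onto $(-y_c,y_c)$ for even $p$, and onto $(-\infty,y_c)$ for odd $p$.

If $y$ lies in a compact subset of this range, $F$ has a uniformly nondegenerate minimum at bounded $\mathbf z$. It persists under the $o(1)$ perturbation.

Conversely, a local minimum of $\mathcal E_\lambda$ in the ball has $\nabla F=o(1)$ and $\nabla^2F\succeq-o(1)$. The first condition gives $y=\psi(x)+o(1)$. Testing the second on $\mathbf A_{\mathbf a}^{-1}\mathbf e_{\mathbf a}$ gives $\psi'(x)\ge-o(1)$. Hence $y$ is within $o(1)$ of the range. Lemmas 6 and 7 conclude the proof. ∎

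## 3. The dynamics: gradient descent at the equator

### 3.1 Why: A trajectory that keeps trying

Without signal, the latitude of the trajectory is asymptotically a Gaussian process $y(t)$ of unit variance. If the trajectory settled in one minimum, $y(t)$ would freeze, and by Theorem 2 we would expect it to remain trapped with positive probability. An aging trajectory instead keeps moving and forgets its past. Its latitude is resampled indefinitely, and eventually becomes large enough for the signal to take over. We now turn this picture into a proof.

### 3.2 How: Linear response and Dynamical Mean-Field Theory

#### 3.2.1 The response to a weak force

Let $\mathbf b(\mathbf s)=-\nabla H(\mathbf s)+\frac pNH(\mathbf s)\mathbf s$. On $\mathcal G$, in the ball of radius $\sqrt N$, we have $|\mathbf b|\le c\sqrt N$, $\|D\mathbf b\|\le c$ and $\|D^2\mathbf b\|\le c/\sqrt N$. Gradient descent reads

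$$
\dot{\mathbf s}=\mathbf b(\mathbf s)+\Lambda x^{p-1}\big(\mathbf e-x\,\mathbf s/N\big). \tag{6}
$$

Let $\mathbf s^0$ be the solution for $\Lambda=0$ with the same initial condition. Let $\Phi(t,t')$ be the propagator generated by $D\mathbf b(\mathbf s^0(t))$. Define

$$
C_N(t,t')=\frac{\mathbf s^0(t)\cdot\mathbf s^0(t')}N,\quad R_N=\frac{{\rm Tr}\,\Phi}N,\quad \mu_N=-\frac{pH(\mathbf s^0)}N,\quad y_N=\mathbf s^0\cdot\mathbf e .
$$

We work on bounded time intervals, and $c$ may depend on their length. Suppose that $\dot{\mathbf m}=\mathbf b(\mathbf m)+\mathbf f(t)$ inside the ball. Set $\boldsymbol\delta=\mathbf m-\mathbf s^0$ and $\Delta=|\boldsymbol\delta(0)|+\int_0^t|\mathbf f|$. Gronwall's lemma and Duhamel's formula give

$$
|\boldsymbol\delta(t)|\le c\Delta,\qquad \boldsymbol\delta(t)=\Phi(t,0)\boldsymbol\delta(0)+\int_0^t\Phi(t,u)\mathbf f(u)\,du+O\big(\Delta^2/\sqrt N\big). \tag{7}
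$$

Now condition on $(H,\mathbf s(0))$ and take $\mathbf e$ uniform. Then $\mathbf e\cdot\Phi\mathbf e$ has mean $R_N$ and variance $O(1/N)$. Both quantities are Lipschitz in time, so uniformly

$$
\mathbf e\cdot\Phi(t,t')\mathbf e=R_N(t,t')+o(1). \tag{8}
$$

Moreover, $y_N$ is asymptotically Gaussian with covariance $C_N$, and

$$
\mathbb E_{\mathbf e}\,\dot y_N^2=|\dot{\mathbf s}^0|^2/N=\dot\mu_N/p,\qquad \mathbb E_{\mathbf e}\,\ddot y_N^2\le c. \tag{9}
$$

In particular, $\sup(|y_N|+|\dot y_N|)=O(1)$.

#### 3.2.2 The mean-field equations

The next statement is a form of the Cugliandolo–Kurchan equations [14], which were proved for Langevin dynamics in [15]. We need them at zero temperature, with the response identified as a trace, so we give a cavity derivation. Let $\xi(q)=q^p$.

**Proposition 9.** *The functions $(\mu_N,C_N,R_N)$ converge in probability, locally uniformly, to deterministic limits. The process $y_N$ converges in law to a centered Gaussian process $y$ with covariance $C$. We have $C(t,t)=R(t,t)=1$ and*

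$$
\partial_tR(t,t')=-\mu(t)R(t,t')+\int_{t'}^t\xi''(C(t,u))R(t,u)R(u,t')\,du, \tag{10}
$$

$$
C(t,t')=R(t,0)R(t',0)+\int_0^t\!\!\int_0^{t'}R(t,u)R(t',u')\,\xi'(C(u,u'))\,du'\,du, \tag{11}
$$

$$
\mu(t)=p\int_0^tR(t,u)\,\xi'(C(t,u))\,du. \tag{12}
$$

*The function $\mu$ increases from $0$ to a finite limit $\mu_\infty$. For $t\ge t'$,*

$$
C\ge0,\qquad R(t,t')\ge e^{-\mu_\infty(t-t')},\qquad 2\big(1-C(t,t')\big)\le\frac{(t-t')(\mu(t)-\mu(t'))}p. \tag{13}
$$

*Proof.* On $\mathcal G$ the three functions are uniformly bounded and Lipschitz, and $y_N$ is tight by (9). Consider any subsequential limit in law. Given $(\mu,C,R)$, the process $y$ is Gaussian with covariance $C$.

*(1) The cavity trajectory.* Take $\mathbf e$ to be the last basis vector and write $\mathbf s=(\boldsymbol\sigma,x)$. Expand

$$
H=H^c(\boldsymbol\sigma)+xG(\boldsymbol\sigma)+\tfrac12x^2G_2(\boldsymbol\sigma)+\cdots .
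$$

These fields are independent. The field $G$ has covariance $\xi'(\boldsymbol\sigma\cdot\boldsymbol\sigma'/N)$, and $G_2$ has variance $O(1/N)$.

Let $\boldsymbol\sigma^c(t)$ be gradient descent for $H^c$, started from $\boldsymbol\sigma(0)$ rescaled to norm $\sqrt N$. Denote its vector field, propagator and observables with a superscript $c$. We condition on $(H^c,\boldsymbol\sigma^c(0))$, with $H^c$ obeying the bounds F1. Then $z(t)=-G(\boldsymbol\sigma^c(t))$ is Gaussian with covariance $\xi'(C^c)$, and is independent of $y_N(0)$. It is tight, because $\dot z$ has bounded variance.

The path $\mathbf m=(\boldsymbol\sigma^c,0)$ solves $\dot{\mathbf m}=\mathbf b(\mathbf m)-z\,\mathbf e$, with $\mathbf m(0)-\mathbf s(0)=-y_N(0)\mathbf e+o(1)$. By (7), $|\mathbf m-\mathbf s^0|=O(1)$. Hence $C^c=C_N+o(1)$ and $\mu^c=\mu_N+o(1)$. Projecting (7) on $\mathbf e$ and using (8), we get in the limit

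$$
y(t)=R(t,0)y(0)+\int_0^tR(t,u)z(u)\,du. \tag{14}
$$

Equating the conditional covariances of the two sides gives (11).

*(2) The response.* Up to $o(1)$ in operator norm,

$$
D\mathbf b(\mathbf s^0(t))=\begin{pmatrix}D\mathbf b^c&-\nabla G\\-\nabla G^T&-\mu^c\end{pmatrix},
$$

where the right side is evaluated at $\boldsymbol\sigma^c(t)$. This differs from $D\mathbf b^c\oplus0$ by a bounded matrix of rank at most two. Duhamel's formula therefore gives $R^c=R_N+o(1)$.

Eliminating the upper block shows that $\mathbf e\cdot\Phi\mathbf e$ solves (10) up to $o(1)$, with the kernel $\xi''(C)R$ replaced by

$$
\nabla G(\boldsymbol\sigma^c(t))\cdot\Phi^c(t,u)\,\nabla G(\boldsymbol\sigma^c(u)).
$$

Conditionally, the two gradients are jointly Gaussian with covariances of norm $O(1/N)$. Their cross-covariance is $N^{-1}\xi''(C^c)\mathbf I$ plus a rank-one term. The kernel therefore has mean $\xi''(C^c)R^c+O(1/N)$ and variance $O(1/N)$. It is Lipschitz in time by F1, so the convergence is uniform. With (8), this proves (10).

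*(3) Closure.* Equations (10) and (14) give

$$
\dot y=-\mu y+z+\int_0^t\xi''(C(t,u))R(t,u)y(u)\,du .
$$

Since $C(t,t)=1$, the conditional mean of $y\dot y$ vanishes. Together with $\xi'(q)+q\xi''(q)=p\xi'(q)$, this gives (12).

Given two solutions of (10)–(12), their maximal difference $d(t)$ up to time $t$ satisfies $d(t)\le c\int_0^td$. The solution is thus unique, and the limit is deterministic.

*(4) Bounds.* Integrate (10) with the factor $e^{-\int\mu}$. The negative part of a product of bounded factors is at most a constant times the sum of their negative parts. The largest negative part $d(t)$ of $R$ and $C$ up to time $t$ thus again satisfies $d(t)\le c\int_0^td$, and vanishes. The lower bound on $R$ follows from (10). The properties of $\mu$ and the last bound in (13) follow from F1, (9) and Cauchy–Schwarz. ∎

#### 3.2.3 Loss of memory

We need the weak ergodicity breaking predicted in [14]. Convergence to the threshold energy for low-temperature Langevin dynamics is proved in [16]. The decomposition into increments used below is in the spirit of incremental message passing [17].

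**Proposition 10.** *For every $t'$, $\ \lim_{t\to\infty}C(t,t')=0$.*

*Proof.* Let $h=\sqrt{\xi''}$, so that $p\int_0^1h=2\sqrt{p(p-1)}$. The function $h$ is strictly increasing because $p\ge3$.

*(1) The energy reaches the threshold.* By (13), $C(t+a,t+b)\to1$ as $t\to\infty$, locally uniformly in $a,b$. We also have $R(t+a,t+b)\le e^{c(a-b)}$, with $c$ independent of $t$. By (10) and Gronwall's lemma, $R(t+a,t+b)\to r(a-b)$, where

$$
\dot r=-\mu_\infty r+p(p-1)\,r*r,\qquad r(0)=1 .
$$

Taking Laplace transforms gives $r(a)=\int\rho(w)e^{(w-\mu_\infty)a}dw$.

All terms in (11) are nonnegative. Setting $t=t'\to\infty$ there gives $1\ge p\,(\int_0^Ar)^2$ for every $A$. So $r$ is integrable, and $\mu_\infty$ is at least the upper edge of $\rho$:

$$
\mu_\infty\ge p\int_0^1h. \tag{15}
$$

*(2) The threshold requires small increments.* Set $C_{-1}=0$. Define $C_k$ by inserting $C_{k-1}$ in place of $C$ in the right side of (11). By the Schur product theorem, as positive semidefinite kernels,

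$$
0\preceq C_0\preceq C_1\preceq\cdots\preceq C,\qquad B_k:=\xi'(C_k)-\xi'(C_{k-1})\succeq0 .
$$

By Picard iteration, $C_k\to C$ locally uniformly. Thus $q_k(t):=C_k(t,t)$ increases from $q_{-1}=0$ to $1$, and $\sum_{k\ge0}B_k=\xi'(C)$. Moreover,

$$
q_{k+1}-q_k=\int_0^t\!\!\int_0^tR(t,u)R(t,u')B_k(u,u')\,du\,du'.
$$

Apply Cauchy–Schwarz to each kernel $B_k$ in (12). This gives

$$
\frac{\mu(t)}p\le\sum_{k\ge0}\sqrt{\big(\xi'(q_k)-\xi'(q_{k-1})\big)(q_{k+1}-q_k)}
\le\frac12\sum_{k\ge0}\Big[\int_{q_{k-1}}^{q_k}h+h(q_k)(q_{k+1}-q_k)\Big].
$$

The second step uses $\xi'(q_k)-\xi'(q_{k-1})\le h(q_k)\int_{q_{k-1}}^{q_k}h$ and the arithmetic-geometric mean inequality. Since $h(0)=0$, rearranging yields

$$
\frac12\sum_{k\ge-1}\int_{q_k}^{q_{k+1}}\big(h(q)-h(q_k)\big)\,dq\le\int_0^1h-\frac{\mu(t)}p .
$$

By (15), the left side tends to zero as $t\to\infty$. Since $h$ is continuous and strictly increasing, every increment $q_{k+1}-q_k$ tends to zero. Hence $q_k(t)\to0$ for each fixed $k$.

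*(3) Conclusion.* Cauchy–Schwarz for the kernels $C_k$ and $C-C_k$ gives

$$
C(t,t')\le\sqrt{q_k(t)}+\sqrt{1-q_k(t')}.
$$

Let $t\to\infty$, and then $k\to\infty$. ∎

### 3.3 What: An easy phase with no critical constant

#### 3.3.1 Either escape, or linear response

Fix $T$ and $B$. Let $\mathcal G_B$ be the event that $\mathcal G$ holds and $|y_N|+|\dot y_N|\le B$ on $[0,T+1]$. Set $V(t)=\int_0^t\Lambda|x|^{p-1}$.

**Lemma 11.** *There is $M=M(T,B,\Lambda_0)$ such that, for $N$ large and all $\Lambda\ge\Lambda_0$, the following holds on $\mathcal G_B\cap\{\tau>T+1\}$. We have $V(T)\le M$ and $|x|\le M$ on $[0,T]$. Moreover, uniformly on that interval,*

$$
x(t)=y_N(t)+\Lambda\int_0^tR(t,u)\,x(u)^{p-1}du+o(1). \tag{16}
$$

*Proof.* By (6) and (7), $|\mathbf s-\mathbf s^0|\le cV$. Hence $|x|\le B+cV$ and $|\mathbf e\cdot\mathbf b(\mathbf s)|\le B+cV$.

Let $\hat x=x$ for odd $p$ and $\hat x=|x|$ for even $p$. Let $\hat x_*$ be the running maximum of its positive part. Before time $\tau$ we have $1-q^2\ge3/4$, so (6) gives, almost everywhere,

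$$
\dot{\hat x}\ge\tfrac34\dot V-B-cV. \tag{17}
$$

Integrating and applying Gronwall's lemma gives $V\le c(1+\hat x_*)$. Therefore

$$
\dot{\hat x}\ge\tfrac34\Lambda_0|x|^{p-1}-c(1+\hat x_*).
$$

Suppose that $\hat x$ reaches a large constant $L_1$ by time $T$. From the first such time on, $\hat x=\hat x_*$ and $\dot{\hat x}\ge\frac12\Lambda_0\hat x^{p-1}$. Since $p\ge3$, for $L_1$ large this forces $\tau\le T+1$.

On $\{\tau>T+1\}$ we thus have $\hat x_*(T)\le L_1$, which bounds $V$ and $|x|$. The force in (6) is then $\Lambda x^{p-1}\mathbf e$, up to an error of integrated norm $O(N^{-1/2})$. Equation (16) follows from (7), (8) and Proposition 9. ∎

#### 3.3.2 Linear response cannot last: proof of Theorem 3

Fix $\varepsilon>0$, and let $\delta=1/(2\mu_\infty)$. By (13), both $R(t,t')$ and $C(t,t')$ are at least $1/2$ when $0\le t-t'\le\delta$.

Choose $L$ so large that the solution of $\dot d=2^{1-p}\Lambda_0d^{p-1}$ with $d(0)=L$ blows up before time $\delta$. By comparison, no nonnegative continuous function $d$ can satisfy

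$$
d(t)\ge L+2^{1-p}\Lambda_0\int_{t_0}^td(u)^{p-1}du\qquad\text{for all }t\in[t_0,t_0+\delta]. \tag{18}
$$

We take $n$ large, depending on $\varepsilon$ and $L$. We then choose times $t_1<\dots<t_n$ such that:

- the intervals $I_i=[t_i,t_i+\delta]$ are disjoint;
- $\delta(\mu_\infty-\mu(t_1))/p\le\varepsilon$;
- the $C(t_i,t_j)$ with $i\ne j$ are so small that the matrix $(C(t_i,t_j))$ has norm at most $2$, and
$$\mathbb P\big(\max_iy(t_i)\le L+2\big)\le\mathbb P(Z\le L+2)^n+\varepsilon .$$

This is possible by Proposition 10. Set $T=t_n+\delta$ and $\mathcal F=\mathcal G_B\cap\{\tau>T+1\}$.

We show that $\limsup\mathbb P(\mathcal F)\le3\varepsilon$ for every $B$ and every sequence $\Lambda\ge\Lambda_0$. Passing to a subsequence, we may assume that $\Lambda\to\Lambda_\infty\in[\Lambda_0,\infty]$.

**Odd $p$.** Here $x^{p-1}\ge0$ and $R\ge0$. On $\mathcal F$, equation (16) gives, for $t\in I_i$,

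$$
x(t)\ge y_N(t)+\frac{\Lambda_0}2\int_{t_i}^tx^{p-1}-o(1).
$$

Since (18) is impossible, with high probability $y_N$ takes a value below $L+1$ in every $I_i$.

By (9), Cauchy–Schwarz and Markov's inequality, the probability that $y_N$ oscillates by more than $1$ on some $I_i$ is asymptotically at most $\delta(\mu_\infty-\mu(t_1))/p\le\varepsilon$. Otherwise $\max_iy_N(t_i)\le L+2$. Hence

$$
\limsup\mathbb P(\mathcal F)\le2\varepsilon+\mathbb P(Z\le L+2)^n\le3\varepsilon .
$$

**Even $p$, with $\Lambda_\infty=\infty$.** On $\mathcal F$, inequality (17) gives $\frac d{dt}|x|\ge-c$. So $|x|\ge|x(0)|/2$ during a time $\min(T,|x(0)|/2c)$. The bound $V(T)\le M$ then forces $x(0)=o(1)$. Since $x(0)$ is asymptotically standard Gaussian, $\mathbb P(\mathcal F)\to0$.

**Even $p$, with $\Lambda_\infty<\infty$.** Let $\mathcal B$ be the set of continuous functions $y$ on $[0,T]$ for which

$$
x(t)=y(t)+\Lambda_\infty\int_0^tR(t,u)\,x(u)^{p-1}du \tag{19}
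$$

has a continuous solution on $[0,T]$. Let $\mathcal B_M$ be the subset for which $|x|\le M$. It is closed, by Gronwall's lemma. On $\mathcal F$, equation (16) places $y_N$ within $o(1)$ of $\mathcal B_M$. Therefore

$$
\limsup\mathbb P(\mathcal F)\le\mathbb P(y\in\mathcal B_M)\le\mathbb P(y\in\mathcal B).
$$

We bound this probability by showing that $\mathcal B$ is thin in the directions $\phi_i=C(\cdot,t_i)\ge0$.

*(1) Monotonicity.* We claim that $\mathcal B$ cannot contain both $y$ and $y'=y+\sum_ia_i\phi_i$, if all $a_i\ge0$ and some $a_j\ge2L$.

Otherwise, let $x$ and $x'$ be the solutions of (19), and set $d=x'-x$. The map $x\mapsto x^{p-1}$ is increasing. So $d$ solves a linear Volterra equation with nonnegative kernel and source, and $d\ge0$. Furthermore $x'^{\,p-1}-x^{p-1}\ge2^{2-p}d^{p-1}$. Since $R$ and $\phi_j$ are at least $1/2$ on $I_j$, the function $d$ satisfies (18) there. This is a contradiction.

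*(2) Decomposition.* The matrix $(C(t_i,t_j))$ has norm at most $2$. By Bessel's inequality, the kernel $C-\frac12\sum_i\phi_i\otimes\phi_i$ is therefore positive semidefinite. We can thus write

$$
y=\sum_{i=1}^n\zeta_i\phi_i+\tilde y,
$$

where the $\zeta_i$ are independent $\mathcal N(0,1/2)$ variables and $\tilde y$ is an independent continuous Gaussian process. Box [B2] then gives $\mathbb P(y\in\mathcal B)\le(\alpha(n+1))^{-1/2}$, where $\alpha>0$ depends only on $L$. This is at most $\varepsilon$ for $n$ large.

> **[B2] Anti-concentration from Sperner's theorem.** The argument follows Erdős' treatment of the Littlewood–Offord problem [18].
>
> Let $U$ be uniform on $[0,1]$ and let $\omega$ be an independent fair bit. For some $\alpha=\alpha(L)>0$, the density of $\mathcal N(0,1/2)$ dominates $\alpha$ times the density of $U+2L\omega$. We may therefore sample the $\zeta_i$ as follows. Each index is *active* with probability $\alpha$, independently. For active indices $\zeta_i=U_i+2L\omega_i$, and for the others $\zeta_i$ has the residual law.
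>
> Condition on everything except the $m$ active bits. By monotonicity, the strings $\omega\in\{0,1\}^m$ for which $y\in\mathcal B$ form an antichain. By Sperner's theorem, they have probability at most
> $$2^{-m}\binom m{\lfloor m/2\rfloor}\le(m+1)^{-1/2}.$$
> Since $m$ is binomial, $\mathbb E(m+1)^{-1}\le(\alpha(n+1))^{-1}$. Jensen's inequality gives the bound.

In all cases $\limsup\mathbb P(\mathcal F)\le3\varepsilon$, with $T$ independent of $B$ and of the sequence $\Lambda$. Letting $B\to\infty$ proves the first claim of Theorem 3. Convergence to a Ground State follows from Lemma 5.

For the converse, let $\Lambda\to0$ and fix $T$. On $\mathcal G_B$ we have $\dot V\le\Lambda(B+cV)^{p-1}$. Hence $V(T)\to0$, the latitude stays bounded, and $\tau>T$ for $N$ large. ∎

*Proof of Corollary 4.* Apply Theorem 3 with $\Lambda_0=1/k$. There are increasing $N_k$ such that, for $N\ge N_k$ and $\Lambda\ge1/k$, the probability of not converging to a Ground State is at most $1/k$. Set $\lambda^*_N=N^{(p-2)/2}/k$ for $N_k\le N<N_{k+1}$. The second statement is Theorem 2 with $\Lambda_\infty=0$. ∎

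## 4. Conclusion

We have seen that, in the spiked tensor problem, easy optimization and topological trivialization occur on very different scales. Gradient descent succeeds at a vanishing multiple of $N^{(p-2)/2}$, where it does not need the signal to remove the metastable states. These disappear only at an exponentially large signal for even $p$, and never for odd $p$.

Two questions remain open here. First, our proof gives no rate for $\lambda_N^*/N^{(p-2)/2}\to0$, and our converse concerns only bounded times. We therefore do not lower the exponent $(p-2)/2$, nor prove that it is optimal at all times. Locating the threshold more precisely requires controlling aging on timescales that grow with $N$. Second, for even $p$ the trivialization point is determined only up to a factor $e^{o(N)}$. Resolving this window calls for the fine statistics of the marginal minima.
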